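\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathsf{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
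\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}

\title{Non-special varieties and non-density of rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05 (11G35, 11J97, 32Q45)}
\keywords{rational points, special varieties, core map, function fields, Witt vectors}

\begin{document}

\begin{abstract}
We show that the rational points of a smooth projective variety over a finitely generated field of characteristic zero lie in finitely many fibres of its core map, away from a proper closed subset of the core that does not change when the field grows. Thus a variety with a dense set of rational points is special, as Campana conjectured, and no Bogomolov--Tschinkel threefold has a dense set of rational points over any such field. The arithmetic input is Vojta's inequality over number fields, from a recent preprint of OpenAI. Without this input, we prove that geometrically special varieties are special, and we remove the Chern class hypothesis from the theorem of Bartsch--Javanpeykar--Rousseau.
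\end{abstract}

\maketitle

\section{Introduction}

Fields have characteristic zero unless we say otherwise, and varieties are geometrically integral. A \emph{fibration} is a dominant rational map with geometrically integral generic fibre.

Campana \cite{Ca04} attached to every smooth projective variety $X$ a canonical fibration $c_X\colon X\dashrightarrow C(X)$, the \emph{core map}. Its base is a point precisely when $X$ is \emph{special}. Otherwise $c_X$ is a fibration of general type (Definition \ref{def:gt}). He proposed the following extension of Lang's conjecture to arbitrary varieties; see \cite[Conjecture~9.20]{Ca04} and \cite[\S13.6]{Ca11}.

\begin{conjecture}[Campana]\label{conj}
Let $X$ be a smooth projective variety over a finitely generated field. Then the rational points of $X$ lie in finitely many fibres of $c_X$, apart from those above a fixed proper closed subset of $C(X)$. In particular, they are not dense unless $X$ is special.
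\end{conjecture}

The first test cases that go beyond Lang's conjecture were found by Bogomolov and Tschinkel \cite{BT}. We use the terminology of \cite[Definition~1.3]{BJR}.

\begin{definition}
Let $\psi\colon S\to\PP^1$ be a non-isotrivial elliptic surface whose only multiple fibre lies over $0$ and has multiplicity $m\geq2$. Let $B$ be a non-isotrivial elliptic surface of Kodaira dimension one, and let $\phi\colon B\to\PP^1$ be a morphism with fibres of genus at least two. Suppose that $D=\phi^{-1}(0)$ is smooth, that $B\setminus D$ is simply-connected, and that $\phi$ and $\psi$ have no common critical value. Then $X=B\times_{\PP^1}S$ is a \emph{BT-threefold}. It is a \emph{BTCP-threefold} if moreover
\[
c_1(B)^2+(1-\tfrac1m)K_B\cdot D>c_2(B)+(\tfrac1m-\tfrac1{m^2})D^2 .
\]
\end{definition}

BT-threefolds are not special. They are nevertheless \emph{weakly-special}: no finite \'etale cover dominates a positive-dimensional variety of general type. Our point of departure is \cite[Theorem~A]{BJR}.

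\begin{theorem}[Bartsch--Javanpeykar--Rousseau]\label{thm:bjr}
For a BTCP-threefold $X$ and a variety $V$ over a finitely generated field $K$, the non-constant points of $X(K(V))$ are not dense in $X_{K(V)}$.
\end{theorem}

It was shown later that abc, and even a polynomial form of it, gives weakly-special varieties without potential density \cite{BCJW,Jav,vS}. In December 2026, OpenAI \cite{OAI} released a proof of Vojta's conjecture with truncated counting functions over number fields. Another proof was announced by Alp\"oge and a collaborator (see \cite[\S1.4]{Tur}). The preprint \cite{OAI} also proves Conjecture \ref{conj} for $X$ of general type. By \cite[Corollary~3.3]{AVA}, Vojta's conjecture gives non-density for BT-threefolds over number fields, as noted in \cite{BJR,BCJW}. That deduction uses that $X\to B$ is an orbifold morphism onto its orbifold base, which is not clear for an arbitrary fibration \cite[\S3.7]{JR}. Its exceptional set also depends on the number field.

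Our main result is Conjecture \ref{conj} in full.

\begin{alphtheorem}\label{thm:A}
Let $X$ be a smooth projective variety over a finitely generated field $K$. There is a closed subset $Z\subsetneq C(X)$ such that, for every finitely generated extension $L/K$, the set $c_X(X(L))\setminus Z$ is finite. In particular, if $X(L)$ is dense in $X_L$ for one such $L$, then $X$ is special.
\end{alphtheorem}

Here and below, a rational map is applied only to the points at which it is defined.

\begin{corollary}\label{cor:bt}
Let $X$ be any BT-threefold over a finitely generated field $K$. There is a closed subset $Z\subsetneq B$ such that, for every finitely generated $L/K$, only finitely many points of $B(L)\setminus Z$ lift to $X(L)$. In particular, $X(L)$ is not dense in $X_L$.
\end{corollary}

Compared with Theorem \ref{thm:bjr}, there is no condition on Chern classes, the constant points are included, and non-density is refined to finiteness on $B$. Finiteness on a dense open of $X$ is impossible, because every smooth fibre of $X\to B$ acquires infinitely many points over a finite extension. We do not address the converse of Conjecture \ref{conj}.

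Theorem \ref{thm:A}, Corollary \ref{cor:bt} and the version for orbifold pairs (Theorem \ref{thm:C}) use one statement from the unrefereed preprint \cite{OAI}, which we recall as Theorem \ref{thm:vojta}. The next two results do not use it.

\begin{alphtheorem}\label{thm:B}
Let $X$ be a smooth projective variety over an algebraically closed field $k$, let $c\colon X\dashrightarrow Y$ be a fibration of general type, and let $V$ be a variety over $k$. Then the points $x\in X(k(V))$ for which $c(x)$ is non-constant are not dense in $X_{k(V)}$.
\end{alphtheorem}

\begin{corollary}\label{cor:geom}
Theorem \ref{thm:bjr} holds for all BT-threefolds. Moreover, every geometrically special smooth projective variety is special.
\end{corollary}

The last assertion is one direction of a conjecture of Javanpeykar and Rousseau \cite{JR}. The case of BTCP-threefolds was settled in \cite[\S8.1]{BJR}.

\subsection{Outline of paper}
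The proof of Theorem \ref{thm:A} has four steps.

\begin{enumerate}
\item In Section \ref{sec:toroidal} we pass to a toroidal model $(Y,D)$ of the base, as in Abramovich's theory of firmaments \cite{Abr}. We find an effective divisor $G\sim N(K_Y+D)-H$, with $H$ ample, which has contact at least $N$ with a point coming from $X$ wherever that point meets $D$. This replaces the orbifold morphism.
\item In Section \ref{sec:witt} we construct logarithmic tensors on all subvarieties outside one closed subset, using jets with values in Witt vectors.
\item In Section \ref{sec:heights} we deduce a height inequality for curves. Applying Vojta's inequality to quotients of subvarieties, we also get an inequality over number fields whose exceptional set is the same for all fields.
\item In Section \ref{sec:specialization} we combine the two inequalities to treat finitely generated fields.
\end{enumerate}
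Section \ref{sec:bt} contains the proofs of Theorem \ref{thm:B} and of the corollaries.

The idea of using Witt jets is due to OpenAI. As reported in \cite[\S1]{GHX}, they are used in \cite[Theorem~14.1, Proposition~14.2]{OAI} to prove a geometric height inequality and to place exceptional curves in hypersurfaces of bounded degree. We know \cite{OAI} only through such accounts, and we need a statement with no assumption of general type. We therefore give complete proofs in Section \ref{sec:witt}, without claiming priority for that section.

\section{Orbifold pairs and fibrations of general type}\label{sec:orb}

A \emph{smooth projective orbifold} $(X,\Delta)$ consists of a smooth projective variety and a divisor $\Delta=\sum_i(1-\frac1{m_i})\Delta_i$ with simple normal crossings support, where $m_i\in\mathbb Z_{\geq2}\cup\{\infty\}$. Take local coordinates in which the components of $\Delta$ are $x_1=0,\dots,x_l=0$. Put $e_i=dx_i/x_i$ for $i\leq l$ and $e_i=dx_i$ for $i>l$. Campana's sheaf $S^N\Omega^q(X,\Delta)$ is locally generated by the tensors
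\begin{equation}\label{eq:gen}
\prod_{i\leq l}x_i^{\lceil k_i/m_i\rceil}\cdot e_{J_1}\cdots e_{J_N}.
\end{equation}
Here each $J$ has $q$ elements, $e_J=\bigwedge_{i\in J}e_i$, and $k_i$ counts how many of $J_1,\dots,J_N$ contain $i$.

\begin{definition}\label{def:gt}
A fibration $c\colon X\dashrightarrow Y$ with $q=\dim Y\geq1$ is \emph{of general type} for $(X,\Delta)$ if, for some $N\geq1$, the rational $N$-canonical forms on $Y$ whose pullbacks lie in $H^0(X,S^N\Omega^q(X,\Delta))$ define a generically finite map.
\end{definition}

This is the description of such fibrations by Bogomolov sheaves. The pair is special if it has no fibration of general type over the algebraic closure. Otherwise its core map is one \cite{Ca04,Ca11}. Being canonical, the core map is defined over the ground field.

\begin{definition}
Let $O$ be a discrete valuation ring. An $O$-point $x$ of a model of $(X,\Delta)$ is \emph{orbifold} if, for each $i$, either $\ord x^*\Delta_i=0$, or $m_i$ is finite and $m_i\leq\ord x^*\Delta_i\leq\infty$.

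Let $L$ be a finitely generated field. A subset of $X(L)$ is \emph{integral} if there are a regular finitely generated ring $R$ with fraction field $L$ and a model of $(X,\Delta)_L$ over $R$ such that every point of the subset extends to an $R$-point that is orbifold at all primes of height one.
\end{definition}

Since $R$ is locally factorial, such an $R$-point gives an orbifold $O$-point for every homomorphism from $R$ to a discrete valuation ring $O$.

\subsection{Main result}
The following theorem contains Theorem \ref{thm:A}. Taking all $m_i=\infty$, it also covers integral points on quasi-projective varieties.

\begin{alphtheorem}\label{thm:C}
Let $(X,\Delta)$ be a smooth projective orbifold over a finitely generated field $K$, and let $c\colon X\dashrightarrow Y$ be a fibration of general type for $(X,\Delta)$. There is a closed subset $Z\subsetneq Y$ such that $c(\Sigma)\setminus Z$ is finite for every finitely generated $L/K$ and every integral set $\Sigma\subset X(L)$. If $\Delta=0$, one may also take $\Sigma=X(L)$.
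\end{alphtheorem}

\section{Toroidal models and contact orders}\label{sec:toroidal}

A \emph{log pair} over a ring is a smooth projective scheme with geometrically connected fibres, together with a relative simple normal crossings divisor. A morphism of log pairs $\iota\colon(V,D_V)\to(X,D)$ is required to satisfy $\iota^{-1}(D)\subset D_V$ as sets.

Let $(X,\Delta)$ be a smooth projective orbifold over an algebraically closed field $k$, and let $c$ be a fibration of $X$ with base of dimension $q\geq1$. By weak toroidalization \cite[Theorem~2.1]{AK}, there are a birational morphism $\pi\colon X'\to X$ and a toroidal morphism of log pairs $f\colon(X',E)\to(Y,D)$, birational to $c$, with $\pi^{-1}(\supp\Delta)\subset E$. We call this a \emph{toroidal model}. We only use that $f^*\Omega^1_Y(\log D)$ is a subbundle of $\Omega^1_{X'}(\log E)$.

\begin{lemma}\label{lem:arc}
Let $\omega$ be a local generator of $\OO(K_Y+D)$. Let $s$ be a local section of $S^N\Omega^q(X,\Delta)$ with $\pi^*s=u\,f^*\omega^N$ for a rational function $u$. Then $u$ is regular wherever $\pi^*s$ and $f^*\omega$ are defined. Let $\gamma$ be a $k[[t]]$-point of this open set which is not contained in $E$. If $\pi\gamma$ is orbifold and $f\gamma(0)\in D$, then $\ord_\gamma u\geq N$.
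\end{lemma}

\begin{proof}
The tensor $\pi^*s$ is logarithmic, and $f^*\omega$ vanishes nowhere as a logarithmic form. So $u$ is regular.

Contract each of the $N$ factors with the logarithmic vector $\theta=\gamma_*(t\,d/dt)$. The result lies in $\gamma^*S^N\Omega^{q-1}_{X'}(\log E)$. If $y$ is an equation of a component of $D$ through $f\gamma(0)$, then $\langle\theta,f^*d\log y\rangle$ has the value $\ord_\gamma f^*y\neq0$ at $t=0$. By the subbundle property, the contraction of $f^*\omega^N$ is nonzero at $t=0$.

It remains to see that the contraction of \eqref{eq:gen} is divisible by $t^N$. Use coordinates centred at $\pi\gamma(0)$. Each contraction with an $e_i$, $i>l$, gives a factor $t$. For $i\leq l$, the form $e_i$ is contracted at most $k_i$ times, and $x_i^{\lceil k_i/m_i\rceil}$ has order at least $k_i$ because $\pi\gamma$ is orbifold.
\end{proof}

\begin{proposition}\label{prop:G}
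Suppose that $c$ is of general type. There are a log pair $(Y,D)$, a smooth projective variety $X'$, a birational morphism $\pi\colon X'\to X$, a morphism $f\colon X'\to Y$ birational to $c$, a very ample divisor $H$, an integer $N\geq1$ and an effective divisor
\[
G\sim N(K_Y+D)-H
\]
which have models over a finitely generated ring $R_0\subset k$ with the following property.
\begin{itemize}
\item[$(\dagger)$] Let $O$ be a discrete valuation ring and an $R_0$-algebra. Let $x$ be an $O$-point of $X'$ such that $\pi(x)$ is orbifold and $y=f(x)$ is not contained in $D\cup G$. If $\ord y^*D>0$, then $\ord y^*G\geq N$.
\end{itemize}
\end{proposition}

\begin{proof}
Take a toroidal model, a very ample $H$, and an integer $N_0$ as in Definition \ref{def:gt}. By Lemma \ref{lem:arc}, the forms in that definition are sections of $\OO(N_0(K_Y+D))$. Let $\mu\colon Y'\to Y$ be a resolution on which their base ideal becomes $\OO(-F)$. Then $N_0\mu^*(K_Y+D)-F$ is big. By Kodaira's lemma, there are $a\geq1$ and an effective $G\sim aN_0(K_Y+D)-H$ with $\mu^*G\geq aF$. Put $N=aN_0$. Lemma \ref{lem:arc} gives $(\dagger)$ for all $k[[t]]$-points whose generic point lies in a certain dense open of $X'$.

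Blow up $X'$ further, so that $\pi^*\Delta+f^*D+f^*G$ has simple normal crossings support $\sum_jE_j$. Spread out so that all intersections of the $E_j$ are smooth over $R_0$, and so that $\pi^*\Delta_i$, $f^*D$ and $f^*G$ keep their expressions in terms of the $E_j$.

Given $x$ as in $(\dagger)$, put $n_j=\ord x^*E_j$. If $n_j=\infty$, then $E_j$ does not occur in $f^*(D+G)$, and we replace $n_j$ by a large integer. The $E_j$ with $n_j>0$ have a common point on the model, and hence over $k$. So there is a $k[[t]]$-point with contact orders $n_j$, and we may choose its generic point in the above dense open. It satisfies the hypotheses of $(\dagger)$ and has the same contact with $G$ as $x$.
\end{proof}

\section{Witt jets and logarithmic tensors on subvarieties}\label{sec:witt}

Let $(X,D)$ be a log pair over an algebraically closed field $k$ and let $M$ be a $\QQ$-divisor on $X$. A \emph{test map} is a morphism of log pairs $\iota\colon(V,D_V)\to(X,D)$ which is generically finite onto its image, with $\dim V\geq1$. We call it \emph{$A$-good for $M$} if there are integers $N\geq1$ and $0\leq e\leq AN$, with $NM$ integral, and a nonzero map
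\[
\iota^*\OO(NM)\longrightarrow\Omega^1_V(\log D_V)^{\otimes e}.
\]

\begin{theorem}\label{thm:tensors}
For every big $\QQ$-divisor $H$ on $X$, there are a constant $A$ and a closed subset $Z\subsetneq X$ such that every test map with image not contained in $Z$ is $A$-good for $K_X+D-H$.
\end{theorem}

In this section $\FF=\ol{\FF}_p$ and $W=W(\FF)$. We write $W_{r+1}(P)$ for the Witt vectors $(a_0,\dots,a_r)$ over an $\FF$-algebra $P$, with Verschiebung $\Ver$ and Teichm\"uller lift $[a]$. Recall that
\begin{equation}\label{eq:witt}
[a]\,(b_j)_j=(a^{p^j}b_j)_j,\qquad \Ver^i[a]\cdot\Ver^j[b]=\Ver^{i+j}[a^{p^j}b^{p^i}].
\end{equation}
In particular, the $(r+1)$-st power of the kernel of $W_{r+1}(P)\to P$ is zero. Also, the $j$-th component of a sum is homogeneous of degree $p^j$ if the $i$-th components of the summands are given degree $p^i$.

\subsection{Witt jet differentials}
Fix $r\geq1$ and a log pair $(X,D)$ over $W$ of relative dimension $n$, with special fibre $(X_0,D_0)$. For an affine open $U\subset X$, the functor $P\mapsto U(W_{r+1}(P))$ is represented by an $\FF$-scheme $J(U)$, the Greenberg transform \cite{Gre} (compare \cite{Bui}). Write $g\mapsto\ul g=(g_0,\dots,g_r)$ for the universal homomorphism $\OO(U)\to W_{r+1}(\OO(J(U)))$. If $y_1,\dots,y_n$ are \'etale coordinates, the lifting property of \'etale maps gives
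\[
\OO(J(U))=\OO(U_0)[\,y_{ij}:1\leq i\leq n,\ 1\leq j\leq r\,].
\]

For $1\leq j\leq r$, give \emph{weight} $jp^j$ to the elements $g_j$, for $g\in\OO_X$, and to the elements $u_j/u_0^{p^j}$, for $u\in\OO_X$ invertible outside $D$. Let $\cA_m$ be the $\OO_{X_0}$-module locally generated by products of such elements of total weight at most $m$. A morphism of log pairs pulls generators back to generators, so sections of $\cA_m$ can be pulled back.

Choose coordinates at a closed point $\xi\in X_0$ with $D=\{y_1\cdots y_l=0\}$. Put $\eta_{ij}=y_{ij}/y_{i0}^{p^j}$ for $i\leq l$ and $\eta_{ij}=y_{ij}$ for $i>l$. Let $P=\OO_{X_0,\xi}[\eta_{ij}]$, where $\eta_{ij}$ has weight $jp^j$. Let $W^\flat(P)\subset W_{r+1}(P)$ consist of the vectors whose $j$-th component has weight at most $jp^j$ for all $j$. The homogeneity of addition and \eqref{eq:witt} show that it is a $W$-subalgebra.

\begin{lemma}\label{lem:graded}
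We have $\ul g\in W^\flat(P)$ for all $g\in\OO_{X,\xi}$. The monomials in the $\eta_{ij}$ of weight at most $m$ form a basis of $\cA_m$ at $\xi$. If $\Fr$ is the absolute Frobenius, then $\cA_m$ has a filtration with graded pieces
\[
\bigotimes_{j=1}^rS^{a_j}\bigl(\Fr^{j*}\Omega^1_{X_0}(\log D_0)\bigr),\qquad\sum_jjp^ja_j\leq m .
\]
\end{lemma}

\begin{proof}
The ring $W^\flat(P)$ contains the $\ul{y_i}$ and maps onto $\OO_{X_0,\xi}$ with nilpotent kernel. Existence and uniqueness of \'etale lifts give the first assertion. A function $u$ invertible outside $D$ is a unit times a monomial in $y_1,\dots,y_l$, so $\ul u/[u_0]\in W^\flat(P)$ as well. This gives the basis.

Compare the universal map to $W_{j+1}(P)$ with the map obtained by setting $\eta_{1j}=\dots=\eta_{nj}=0$. They differ by a derivation with values in the square-zero ideal $\Ver^j[P]$, on which $g$ acts through $g_0^{p^j}$. Hence
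\[
g_j=\sum_i(\partial g/\partial y_i)_0^{p^j}\,y_{ij}+(\text{a polynomial in the $\eta_{ij'}$ with $j'<j$}).
\]
Thus, up to terms in earlier variables, $g_j$ transforms as $\Fr^{j*}dg$ and $u_j/u_0^{p^j}$ transforms as $\Fr^{j*}d\log u$. Let $a_j$ be the degree of a monomial in $\eta_{1j},\dots,\eta_{nj}$. Ordering monomials lexicographically by $(a_r,\dots,a_1)$ gives a filtration that is independent of the coordinates and has the stated quotients.
\end{proof}

From now on $R$ is a finitely generated domain of characteristic zero, $(X,D)$ is a log pair over $R$ of relative dimension $n\geq1$, and $H$ is a relatively ample $\QQ$-divisor. We freely invert nonzero elements of $R$. Given $R\to W$, we apply the above notation to $X_W$. The next lemma adapts Demailly's probabilistic argument \cite{Dem}, in an algebraic form close to that of Cadorel \cite{Cad}.

\begin{lemma}\label{lem:exist}
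There are $r\geq1$ and $\lambda\in\QQ_{>0}$ such that, for every $p$ and every $R\to W$, the bundle $\cA_m(-\lambda m(K_X+D-H))$ has a nonzero section on $X_0$ for all sufficiently large and divisible $m$.
\end{lemma}

\begin{proof}
Choose a birational morphism $\mu\colon X'\to X$, with $X'$ smooth and projective, such that $\mu^*\Omega^1_X(\log D)$ is an iterated extension of line bundles $M_1,\dots,M_n$. Choose an ample $\QQ$-divisor $H'$ with $\mu^*H-H'$ effective. We may assume that these properties hold in all fibres.

Fix finitely many very ample bundles on $X'$ generating a group that contains the $M_i$ and a multiple of $H'$. Write $L_v$ for their combination with integer coefficient vector $v$. Uniformly over the fibres,
\begin{equation}\label{eq:lip}
|h^i(L_v)-h^i(L_{v'})|\ll|v-v'|\,(1+|v|+|v'|)^{n-1}\quad\text{and}\quad h^i(L_v)\ll(1+|v|)^n .
\end{equation}
Indeed, fix a smooth divisor in each of the very ample systems. The restriction sequences deduce the first estimate from the second one on these divisors. The first implies the second, so both follow by induction on the dimension.

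By Lemma \ref{lem:graded}, the bundle $\mathcal E=\mu^*\cA_m\otimes\OO(\lambda m(H'-\sum_iM_i))$ is an iterated extension of the line bundles
\[
\lambda mH'+\sum_i\Bigl(\sum_jp^ja_{ij}-\lambda m\Bigr)M_i,\qquad a_{ij}\geq0,\quad\sum_{i,j}jp^ja_{ij}\leq m .
\]
The function $h^0-h^1$ is superadditive in extensions, so $h^0(\mathcal E)$ is at least its sum over these line bundles. As $m\to\infty$, the points $t=(jp^ja_{ij}/m)$ equidistribute in the simplex $\{t_{ij}\geq0,\ \sum t_{ij}\leq1\}$. Put
\[
\tau_i=\sum_j\frac{t_{ij}}j,\qquad\lambda=\frac1{nr+1}\sum_{j=1}^r\frac1j,\qquad\delta=\sum_i\Bigl|\frac{\tau_i}\lambda-1\Bigr| .
\]
By \eqref{eq:lip}, the average of $(h^0-h^1)/(\lambda m)^n$ has lower limit at least
\begin{equation}\label{eq:avg}
(H')^n/n!-c_0\,\mathbb E\bigl[\delta(1+\delta)^{n-1}\bigr],
\end{equation}
where $\mathbb E$ is the mean on the simplex and $c_0$ is independent of $r$ and of the fibre.

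A uniform point of the simplex can be written $t_{ij}=\epsilon_{ij}/\sigma$. Here $\sigma$ is the sum of $nr+1$ independent standard exponential variables, among them the $\epsilon_{ij}$, and $\sigma$ is independent of $t$. Therefore
\[
\mathbb E[\tau_i^s]=\frac{\mathbb E\bigl[(\sum_j\epsilon_{ij}/j)^s\bigr]}{(nr+1)\cdots(nr+s)} .
\]
As $r\to\infty$, the mean of $\sum_j\epsilon_{ij}/j$ diverges, while its higher cumulants $(s-1)!\sum_jj^{-s}$ stay bounded. So every moment of $\tau_i/\lambda$ tends to $1$, and every positive moment of $\delta$ tends to $0$. Hence \eqref{eq:avg} is positive for large $r$, and $\mathcal E$ has a nonzero section. Multiply it by the section of $\lambda m(\mu^*H-H')$ and descend to $X_0$.
\end{proof}

\subsection{A zero estimate}
Consider the algebraic group $\WW=W_{r+1}^n=J(\mathbb A^n)$ over $\FF$, of dimension $\nu=n(r+1)$. Give its coordinate $x_{ij}$ \emph{degree} $p^j$, for $0\leq j\leq r$. For a polynomial $s$, use the group law to expand $s(a+z)=\sum_\beta s_\beta(a)z^\beta$ in monomials of the $z_{ij}$. The \emph{index} $\ind_as$ is the least degree of a monomial $z^\beta$ with $s_\beta(a)\neq0$. We follow the proof of Faltings's product theorem \cite{Fal}.

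\begin{lemma}\label{lem:zero}
Let $0<\eta\leq1$, let $d=(\nu/\eta)^\nu$, and suppose that $p>d$. Let $s\neq0$ have degree at most $m$, where $m>0$. If $\ind_as>\eta m$ at all points of an irreducible closed subset $T\subset\WW$, then the projection of $T$ to $\mathbb A^n=W_1^n$ lies in a hypersurface of degree at most $d$.
\end{lemma}

\begin{proof}
Put $\theta=\eta/\nu$. For $\sigma\geq0$, the locus $\Xi(\sigma)$ where the index exceeds $\sigma$ is a proper closed subset. It is defined by the $s_\beta$ with $\deg z^\beta\leq\sigma$, and these have degree at most $m$. Choose nested irreducible components of $\Xi(0)\supset\Xi(\theta m)\supset\dots\supset\Xi(\nu\theta m)$ containing $T$. Two consecutive ones coincide. So some component $Z\supset T$ of some $\Xi(\sigma)$ lies in $\Xi(\sigma+\theta m)$.

Expanding $s(a+z+z')$ shows that the equations of $\Xi(\sigma)$ have index greater than $\theta m$ on $Z$. Let $\kappa$ be the codimension of $Z$, and take $\kappa$ general linear combinations $g_1,\dots,g_\kappa$ of these equations. Their zero scheme has $Z$ as a component, say with multiplicity $\ell$. We bound $Q\ell$ from both sides, where $Q=\prod_{i,j}p^j$ is the degree of the flat substitution $x_{ij}=w_{ij}^{p^j}$.

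\emph{Lower bound.} Let $\omega_{ij}$ be the invariant form equal to $dx_{ij}$ at the origin. Choose a set $I$ of indices such that the $\omega_{ij}|_Z$ with $(i,j)\in I$ form a basis of $\Omega^1_{\FF(Z)/\FF}$. Choose it greedily, starting with the largest $j$. At a general point $a\in Z$, the functions $(x-a)_{ij}$ with $(i,j)\in I$ are local coordinates on $Z$. Together with $g_1,\dots,g_\kappa$, they therefore have intersection multiplicity $\ell$ at $a$. Translate $a$ to the origin and substitute. An intersection multiplicity is at least the product of the multiplicities of the equations \cite[\S12.4]{Ful}, so
\[
Q\ell\geq(\theta m)^\kappa\,p^{\sum_Ij}.
\]

\emph{Upper bound.} Let $Z_j$ be the closure of the image of $Z$ in $W_{j+1}^n$. Put $\delta_0=\dim Z_0$ and $\delta_j=\dim Z_j-\dim Z_{j-1}$. Form a transcendence basis of $\FF(Z)$ from $\delta_0$ general linear forms in the $x_{i0}$ and, for each $j\geq1$, from $\delta_j$ of the $x_{ij}$. It defines a generically finite map $Z\to\mathbb A^{\dim Z}$ of degree at least $\deg Z_0$. Add the equations of a general fibre to the $g_i$ and substitute. B\'ezout's inequality for isolated solutions \cite[\S12.3]{Ful} gives
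\[
Q\ell\deg Z_0\leq m^\kappa\,p^{\sum j\delta_j}.
\]

Let $b_l$ be the rank of the forms $\omega_{ij}|_Z$ with $j>l$. By the greedy choice, $\sum_Ij=\sum_{l=0}^{r-1}b_l$. Also $\sum j\delta_j=\sum_{l=0}^{r-1}(\dim Z-\dim Z_l)$. The two bounds give
\[
\deg Z_0\cdot\prod_{l=0}^{r-1}p^{\,b_l-\dim Z+\dim Z_l}\leq d .
\]
The $\omega_{ij}$ with $j\leq l$ come from $W_{l+1}^n$, so they have rank at most $\dim Z_l$ on $Z$. Thus all the exponents are non-negative. As $p>d$, they vanish, and $\deg Z_0\leq d$. It remains to exclude $Z_0=\mathbb A^n$.

In that case $b_0=\dim Z-n$. Let $\partial_{ij}$ be the invariant vector fields dual to the $\omega_{ij}$. The common kernel of the $\omega_{ij}$ with $j>0$ has rank $n$, so $\partial_{10},\dots,\partial_{n0}$ are tangent to $Z$. Now if $\epsilon_1^2=\dots=\epsilon_p^2=0$, then Wilson's theorem and homogeneity give
\[
[\epsilon_1]+\dots+[\epsilon_p]=(\epsilon_1+\dots+\epsilon_p,\ \epsilon_1\cdots\epsilon_p,\ 0,\dots,0).
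\]
Applying $\Ver^j$ and taking the coefficient of $\epsilon_1\cdots\epsilon_p$, we get $\partial_{ij}^{\,p}=\partial_{i,j+1}$ for $j<r$. So all the $\partial_{ij}$ preserve the ideal of $Z$. This forces $Z=\WW$, which is absurd.
\end{proof}

\subsection{Differentiating Witt jet differentials}
Fix a canonical divisor $K_X$ and a finite flat morphism $\varpi\colon X\to\PP^n_R$. Choose a relative hypersurface $B'\subset\PP^n_R$ containing the hyperplane at infinity, such that $B=\varpi^*B'$ contains the supports of $D$, $K_X$ and $H$, and such that $\varpi$ is \'etale on $U=X\setminus B$. Let $x_1,\dots,x_n$ be the affine coordinates of $\PP^n$, and let $\partial^{[\alpha]}$ be the corresponding divided derivatives on $U$.

A point $a$ of $J(U)$ can be translated by any $z\in\WW$ with nilpotent coordinates, through the formula $g(a+z)=\sum_\alpha(\partial^{[\alpha]}g)(a)z^\alpha$ in Witt vectors. So $s_\beta$ and $\ind_as$ make sense for $s\in\OO(J(U))$.

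\begin{lemma}\label{lem:derive}
Given $r$, there is an integer $c$, independent of $p$ and of $R\to W$, with the following property. Let $L$ be a divisor on $X$ supported on $B$, with $L\leq m'B$ for an integer $m'\geq0$. Let $0\neq s\in H^0(X_0,\cA_m(L))$. Then:
\begin{enumerate}
\item $s_\beta\in H^0(X_0,\cA_m(L+c\deg(z^\beta)B))$ for all $\beta$;
\item in $\OO(J(U))$, the element $s$ divides a nonzero polynomial in the $x_{ij}$ of degree at most $c(m+m')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work at $\xi$ as in Lemma \ref{lem:graded}, and let $b$ be an equation of $B$. Choose $e\geq2$ so that all $b^{e-2}\partial/\partial x_i$ are regular; one $e$ works on all of $X$. For $g\in\OO_{X,\xi}$ we then have
\begin{equation}\label{eq:poles}
\partial^{[\alpha]}g\in b^{-(e-1)|\alpha|}\OO_{X,\xi}.
\end{equation}
Indeed, this follows by induction after inverting $p$, and it is clear after inverting $b$. Moreover $([b_0]-\ul b)^{r+1}=0$, so
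\begin{equation}\label{eq:teich}
[b_0]^{r+1}=\ul b\,\rho\quad\text{with }\rho\in W^\flat(P).
\end{equation}
Put $c_1=e(r+1)$.

(1) Let $P'$ be the quotient of $P[z_{ij}]$ by any power of the ideal $(z_{ij})$, where the $z_{ij}$ have weight $0$. Let $a$ be the universal point and put $a'=a+[b_0]^{c_1}z$. By \eqref{eq:poles} and \eqref{eq:teich},
\[
g(a')=\sum_\alpha\ul{b^{e|\alpha|}\partial^{[\alpha]}g}\cdot(\rho^ez)^\alpha\ \in\ \ul g+\ul b\cdot(z_1,\dots,z_n)W^\flat(P').
\]
If $g$ divides $b$, then $g(a')$ is therefore $\ul g$ times a unit of $W^\flat(P')$. Thus $\eta_{ij}(a')$ lies in $P'$ and has weight at most $jp^j$, while a local generator of $\OO(L)$ is multiplied by a unit of weight $0$. So the coefficients of
\[
s(a')=\sum_\beta b_0^{\,c_1\deg z^\beta}s_\beta\,z^\beta
\]
lie in $\cA_m(L)$.

(2) Let $a^0$ be the point with values in $W_{r+1}(\OO_{X_0,\xi})$ obtained by setting all $\eta_{ij}=0$. Then
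\[
\ul g=\sum_{|\alpha|\leq r}(\partial^{[\alpha]}g)(a^0)\,(\ul x-x(a^0))^\alpha .
\]
Let $P_1=\OO_{X_0,\xi}[x_{ij}:j\geq1]$. As the $bx_i$ are regular, \eqref{eq:poles} and \eqref{eq:teich} show that $[b_0]^{rc_1}\ul g\in W_{r+1}(P_1)$. Hence $\eta_{ij}\in b_0^{-(rc_1+1)p^j}P_1$.

It follows that $s$ is a polynomial in the $x_{ij}$ with $j\geq1$ whose coefficients are sections of $\OO(tB)$, where $t=m'+(rc_1+1)m$. Its weight, and hence its degree in these variables, is at most $m$. Take its norm along $\varpi$, and multiply by the $(t\deg\varpi)$-th power of the affine equation of $B'$. This gives the required polynomial.
\end{proof}

\subsection{Return to characteristic zero}

\begin{proposition}\label{prop:good}
There are constants $A$ and $d$ with the following property. Let $R\to k$ be a homomorphism to an algebraically closed field of characteristic zero, and let $\iota\colon(V,D_V)\to(X,D)_k$ be a test map. If $\varpi\iota(V)$ lies neither in $B'$ nor in a hypersurface of degree at most $d$, then $\iota$ is $A$-good for $K_X+D-3H$.
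\end{proposition}

\begin{proof}
Take $r$ and $\lambda$ from Lemma \ref{lem:exist}, and $c$ from Lemma \ref{lem:derive}. For the sections of Lemma \ref{lem:exist}, the polynomial of Lemma \ref{lem:derive}(2) has degree at most $Cm$, with $C$ fixed. Choose a rational $0<\eta\leq1$ such that $\lambda H-cC\eta B$ is relatively ample, and put $d=(\nu/\eta)^\nu$.

Let $\PP\to V$ be the $r$-fold fibre power of $\PP(\Omega^1_V(\log D_V))$, with tautological classes $\zeta_1,\dots,\zeta_r$. For $\tau$ in the compact set $\mathcal S=\{\tau_j\geq0,\ \sum\tau_j\leq1/\lambda\}$, put
\[
\Theta(\tau)=\sum_j\tau_j\zeta_j-\iota^*(K_X+D-2H).
\]
We claim that some $\Theta(\tau)$ is pseudo-effective. By \cite[Theorem~2.2]{BDPP} and compactness, it suffices to find a $\Theta(\tau)$ that is non-negative on a given finite collection of covering families of curves on $\PP$.

Spread out $\iota$ and these families over a smooth $\mathbb Z$-algebra $R'\subset k$ containing the image of $R$. After localizing, the families are covering and the hypothesis on $\varpi\iota(V)$ holds in every fibre. Choose a homomorphism $R'\to W$ with $p>d$, and take a section $s$ as in Lemma \ref{lem:exist}.

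Let $V^\circ\subset\iota^{-1}(U)\setminus D_V$ be an affine open meeting $V_0$. The scheme $J(V^\circ)$ is irreducible and maps onto $V^\circ_0$. Apply Lemma \ref{lem:zero} to the closure of its image in $\WW$ and to the polynomial multiple of $s$. We obtain a point in the image of $J(V^\circ)$ at which $s$ has index at most $\eta Cm$. By Lemma \ref{lem:derive}(1), some $s_\beta$ with $\deg z^\beta\leq\eta Cm$ pulls back to a nonzero section on $V_0$ of
\[
\cA_m\otimes\iota^*\OO\bigl(-\lambda m(K_X+D-H)+c\deg(z^\beta)B\bigr).
\]
Take its leading term for the filtration of Lemma \ref{lem:graded} on $V_0$. For any vector bundle $\mathcal E$ we have $S^a(\Fr^{j*}\mathcal E)\subset S^{ap^j}\mathcal E$, so the leading term defines an effective divisor on $\PP_0$. Put $\tau_j=p^ja_j/(\lambda m)$. Then $\tau\in\mathcal S$, and by the choice of $\eta$ the class $\Theta(\tau)$ is the sum of an effective class and a nef class on $\PP_0$. It is thus non-negative on our families, and the claim follows.

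As $\iota^*H$ is big on $V$, the class $\sigma\sum_j\zeta_j+\iota^*H$ is big on $\PP$ for small $\sigma>0$. Add it to $\Theta(\tau)$ and perturb the coefficients of the $\zeta_j$ to positive rational numbers $\tau'_j$. For some $N$ we get a nonzero section of
\[
\bigotimes_jS^{N\tau'_j}\Omega^1_V(\log D_V)\otimes\iota^*\OO(-N(K_X+D-3H)),\qquad\sum_j\tau'_j\leq A:=1+1/\lambda .
\]
In characteristic zero, symmetric powers embed in tensor powers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensors}]
We return to the notation of the theorem and prove the following by induction on $l$. For every bounded family $(X_u)_{u\in T}$ of closed subsets of $X$ of dimension at most $l$, there are $A$ and $Z$ which work for all test maps with image in some $X_u$. The case $l=0$ is vacuous, and the case $l=\dim X$ gives the theorem.

By noetherian induction on $T$, we may shrink $T$ and pass to finite covers. So assume that $T$ is a smooth affine variety with $\Omega^1_T$ trivial, and that the $X_u$ are integral of dimension $l$. We may also assume that their union is dense in $X$, since otherwise we take its closure for $Z$. Resolving the total space gives a log pair $(\mathcal X,\mathcal D)$ over $T$ and a morphism $\mu\colon\mathcal X\to X$, birational from $\mathcal X_u$ onto $X_u$, with $\mathcal D=\mu^{-1}(D)_{\mathrm{red}}$.

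Generically, $\Omega^1_{\mathcal X}$ is spanned by its subsheaves $\mu^*\Omega^1_X$ and $\Omega^1_T$. So wedging with a suitable form from $T$ gives a nonzero map $\mu^*\OO(K_X+D)\to\OO(K_{\mathcal X/T}+\mathcal D)$. Also, $\mu^*H$ is big on the generic fibre. After shrinking $T$, we thus have
\[
K_{\mathcal X/T}+\mathcal D-3H'\sim_\QQ\mu^*(K_X+D-H)+E,
\]
with $H'$ relatively ample, and $E$ effective and containing no fibre.

Descend $(\mathcal X,\mathcal D)$ and $H'$ to a finitely generated subring of $\OO(T)$, and apply Proposition \ref{prop:good}. Consider the images in $X$ of the divisors excluded by that proposition, of the $E_u$, and of the exceptional loci of $\mathcal X_u\to X_u$. They form a bounded family of dimension less than $l$, to which the induction hypothesis applies.

Any test map into $X_u$ whose image lies in none of these sets lifts to a test map $(V',D_{V'})\to(\mathcal X_u,\mathcal D_u)$. Here $V'\to V$ is birational, and $D_{V'}$ consists of the preimage of $D_V$ and the exceptional divisors. The lift is $A$-good for $K_{\mathcal X_u}+\mathcal D_u-3H'$. Multiplying by the section of a multiple of $E$, we see that it is $A$-good for $\mu^*(K_X+D-H)$. The resulting tensor descends to $V$, because $V'\to V$ is an isomorphism outside a subset of codimension two in $V$.
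\end{proof}

\section{Height inequalities with a fixed exceptional set}\label{sec:heights}

Let $F$ be a number field and $S$ a finite set of places containing the archimedean ones. For an effective divisor $D$ on a projective variety and an $F$-point $y\notin D$, we put
\[
N_S(D,y)=\frac1{[F:\QQ]}\sum_{v\notin S}\ord_v(y^*D)\log\mathrm Nv .
\]
We define $N^{(1)}_S(D,y)$ in the same way, with $\min(1,\ord_v)$ in place of $\ord_v$. Changing $S$ or the model changes $N_S^{(1)}$ by $O(1)$, and $N_S(D,\cdot)\leq h_D+O(1)$. We use the following case of \cite[Theorem~A]{OAI}; it is \cite[Conjecture~2.3]{Vo98} for rational points.

\begin{theorem}[OpenAI]\label{thm:vojta}
Let $(Y,D)$ be a log pair over $F$, let $H$ be ample and let $\varepsilon>0$. There is a closed subset $Z\subsetneq Y$ containing $D$, which may depend on $F$ and $S$, such that
\[
h_{K_Y+D}(y)\leq N^{(1)}_S(D,y)+\varepsilon h_H(y)+O(1)\qquad\text{for all }y\in(Y\setminus Z)(F).
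\]
\end{theorem}

\subsection{Tensors and integral points}
A sequence of points is \emph{generic} if every proper closed subset contains only finitely many of its terms.

\begin{lemma}\label{lem:taut}
Let $(V,D_V)$ be a positive-dimensional log pair over $F$, with an ample divisor $H_V$. Let $M$ be a line bundle admitting a nonzero map to $\Omega^1_V(\log D_V)^{\otimes e}$ for some $e\geq0$. Then every generic sequence $(P_i)$ of $S$-integral points of $V\setminus D_V$ satisfies $\limsup h_M(P_i)/h_{H_V}(P_i)\leq0$.
\end{lemma}

\begin{proof}
Pass to a subsequence realizing the upper limit, along which
\[
\alpha(L)=\lim h_L(P_i)/h_{H_V}(P_i)
\]
exists for all line bundles $L$ on $V_{\ol\QQ}$. Then $\alpha$ depends only on the numerical class and is non-negative on effective divisors. So $\alpha$ is a movable class \cite{BDPP}. We take slopes with respect to $\alpha$. Harder--Narasimhan filtrations exist, and $\mu_{\max}$ is additive in tensor products \cite{GKP}. It therefore suffices to prove that $\mu_{\max}(\Omega^1_V(\log D_V))\leq0$.

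Suppose not. Let $\mathcal F\subset T_V(-\log D_V)$ be the part of the Harder--Narasimhan filtration with positive slopes, possibly zero, and let $\mathcal Q$ be the quotient. The slopes of $\mathcal Q$ are non-positive and one of them is negative. So $\mathcal Q$ has rank $q\geq1$, and $\mathcal L=\det\mathcal Q^\vee\subset\Omega^q_V(\log D_V)$ satisfies $\alpha(\mathcal L)>0$.

The Lie bracket $\mathcal F\otimes\mathcal F\to\mathcal Q$ vanishes for slope reasons. Hence the saturation of $\mathcal F$ in $T_V$ is zero or a foliation of positive minimal slope. Such a foliation has algebraic leaves by Campana--P\u aun \cite[Theorem~1.1]{CP}. Thus $\mathcal L$ is generically the pullback of the canonical bundle of the base of a fibration.

Enlarge $F$ and $S$, and take a toroidal model $f\colon(V',E)\to(Y,D)$ of this fibration, with $\pi\colon V'\to V$. Apply Lemma \ref{lem:arc} with $\Delta=D_V$ and $N=1$. It gives a map $\pi^*\mathcal L\to f^*\OO(K_Y+D)$. Using arcs transversal to a component, we see that its zero divisor $G$ contains every component of $f^{-1}(D)$ not contained in $\pi^{-1}(D_V)$. Almost all $P_i$ lift to $V'$, and the lifts avoid $\pi^{-1}(D_V)$ outside $S$. Hence
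\[
N^{(1)}_S(D,f(P_i))\leq N_S(G,P_i)\leq h_{K_Y+D}(f(P_i))-h_{\mathcal L}(P_i)+O(1).
\]
The sequence $(f(P_i))$ is generic in $Y$, and its ample heights are $O(h_{H_V}(P_i))$. So Theorem \ref{thm:vojta} gives $\alpha(\mathcal L)\leq0$, a contradiction.
\end{proof}

\subsection{Truncated inequalities}

\begin{theorem}\label{thm:ineq}
Let $(Y,D)$ be a log pair over an algebraically closed field $k$, let $H$ be ample and let $\varepsilon>0$. There are a constant $A$ and a closed subset $Z\subsetneq Y$ containing $D$ with the following properties.
\begin{enumerate}
\item For every smooth projective curve $C$ of genus $g$ and every $y\colon C\to Y$ with $y(C)\not\subset Z$,
\[
\deg y^*(K_Y+D)\leq\#y^{-1}(D)+\varepsilon\deg y^*H+A(g+1).
\]
\item If $k=\ol\QQ$, then the inequality of Theorem \ref{thm:vojta} holds outside $Z$ for every number field of definition $F$ and every $S$, with $O(1)$ depending on $F$ and $S$.
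\end{enumerate}
Part \textup{(1)} does not depend on Theorem \ref{thm:vojta}.
\end{theorem}

\begin{proof}
We record the contact orders in auxiliary variables, in the spirit of Vojta \cite{Vo00} and of the Campana stacks of \cite{BJ}. Write $D=D_1+\dots+D_l$. Choose an integer $M\geq1$ with $\varepsilon H-(3D+2H)/M$ ample, and put $\Lambda=\{0,\dots,M\}^l\setminus\{0\}$.

Let $\mathcal T\to Y$ be the $\mathbb G_m^l$-torsor of trivializations of the $\OO(D_i)$. The canonical sections define a morphism $\sigma\colon\mathcal T\to\mathbb A^l$, which is smooth because $D$ has simple normal crossings. Thus
\[
Y^\sharp=\Bigl\{(\tau,z)\in\mathcal T\times\mathbb A^\Lambda:\ \sigma_i(\tau)=\prod_{\lambda\in\Lambda}z_\lambda^{\lambda_i}\ \text{ for all }i\Bigr\}
\]
is smooth over $\mathbb A^\Lambda$, and contains $Y^\circ=(Y\setminus D)\times\mathbb G_m^\Lambda$ as a dense open. A point $(y,z)$ of $Y^\circ$ over a discretely valued field is integral on $Y^\sharp$ as soon as
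\begin{equation}\label{eq:int}
\ord z_\lambda\geq0\ \text{ for all }\lambda,\qquad\ord y^*D_i=\sum_\lambda\lambda_i\ord z_\lambda\ \text{ for all }i .
\end{equation}

Compactify $Y^\sharp$ to a log pair $(Y^+,\partial)$ with a morphism to $Y\times(\PP^1)^\Lambda$. We omit pullbacks, and write $\Phi$ for the sum of the zero divisors of the $z_\lambda$. A logarithmic top form for the open subset $Y^\circ\subset Y\times(\PP^1)^\Lambda$ has at most simple poles on $Y^+$, all contained in $\partial\cup\Phi$. Hence
\begin{equation}\label{eq:can}
K_{Y^+}+\partial\sim K_Y+D-\Phi+E,\qquad E\geq0 .
\end{equation}
Apply Theorem \ref{thm:tensors} to $(Y^+,\partial)$ and the big divisor $H^+=(H+\Phi)/M$. Enlarge the resulting closed set $Z^+$ so that it contains $E$. Let $Z$ consist of $D$ and of the points $y\notin D$ with $\{y\}\times\mathbb G_m^\Lambda\subset Z^+$. This is a proper closed subset of $Y$.

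We will use that a nonzero vector $(n_i)\in\mathbb Z_{\geq0}^l$ is a sum of $\lceil\max n_i/M\rceil$ elements of $\Lambda$. This number is at most $1+\sum n_i/M$, and also at most $\sum n_i$.

(1) We may assume that $y$ is non-constant. There are effective divisors $Q_\lambda$ on $C$ with $y^*D_i=\sum_\lambda\lambda_iQ_\lambda$ and
\[
\sum_\lambda\deg Q_\lambda\leq\min\bigl(\#y^{-1}(D)+\tfrac1M\deg y^*D,\ \deg y^*D\bigr).
\]
Fix $c_0\in C$. By Riemann--Roch there are functions $z_\lambda$ with divisor $Q_\lambda+Q'_\lambda-(\deg Q_\lambda+g)c_0$, where $Q'_\lambda$ is effective of degree $g$. After scaling them, the curve $(y,z)$ is not contained in $Z^+$. By \eqref{eq:int}, it meets $\partial$ in at most $1+g|\Lambda|$ points. So Theorem \ref{thm:tensors} bounds its degree with respect to $K_{Y^+}+\partial-H^+$ by $O(g+1)$. Since $\deg z_\lambda\leq\deg Q_\lambda+g$, we deduce from \eqref{eq:can} that
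\[
\deg y^*(K_Y+D)\leq\#y^{-1}(D)+\tfrac1M\deg y^*(2D+H)+O(g+1).
\]

(2) Enlarge $F$ and $S$ so that everything is defined over $\OO_{F,S}$, and so that this ring is principal and has infinitely many units. We claim that
\begin{equation}\label{eq:plus}
h_{K_{Y^+}+\partial}\leq2h_{H^+}+O(1)
\end{equation}
on the $S$-integral points of $Y^\sharp$ not lying in $Z^+$.

If not, infinitely many of them satisfy $h_{K_{Y^+}+\partial-H^+}\geq h_{H^+}$. Take a closed subset of $Y^+$ that is minimal among those containing infinitely many of these points. It is a positive-dimensional subvariety not contained in $Z^+$, and the points in it form a generic sequence. Resolve it to get a test map $\iota\colon(V,D_V)\to(Y^+,\partial)$ with $D_V=\iota^{-1}(\partial)$. After enlarging $F$ and $S$, almost all of the points lift to integral points of $V\setminus D_V$. As $\iota^*H^+$ is big, Theorem \ref{thm:tensors} and Lemma \ref{lem:taut} give a contradiction. This proves \eqref{eq:plus}.

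Let $y\in(Y\setminus Z)(F)$. Decompose the contact orders as before, and choose $z_\lambda\in\OO_{F,S}$ satisfying \eqref{eq:int} outside $S$. By the unit theorem we may assume that, for each $\lambda$, the numbers $\log|z_\lambda|_v$ with $v\in S$ differ by $O(1)$. Then
\begin{equation}\label{eq:z}
\sum_\lambda h(z_\lambda)\leq\min\bigl(N^{(1)}_S(D,y)+\tfrac1Mh_D(y),\ h_D(y)\bigr)+O(1).
\end{equation}
The fibres of $Z^+\cap Y^\circ$ over $Y\setminus Z$ lie in hypersurfaces of $\mathbb G_m^\Lambda$ of bounded degree. So, multiplying the $z_\lambda$ by units from a fixed finite set, we can arrange that $(y,z)\notin Z^+$. Now \eqref{eq:can}, \eqref{eq:plus} and \eqref{eq:z} give
\[
h_{K_Y+D}(y)\leq N^{(1)}_S(D,y)+\tfrac1Mh_{3D+2H}(y)+O(1).\qedhere
\]
\end{proof}

\section{A specialization argument and the proof of Theorem \ref{thm:C}}\label{sec:specialization}

\begin{proof}[Proof of Theorem \ref{thm:C}]
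We may replace $K$ by a finite extension and $Y$ by a birational model. So assume that the data of Proposition \ref{prop:G} are defined over a smooth $\mathbb Z$-algebra $R_0$ with fraction field $K$. Then $T=\Spec(R_0\otimes\QQ)$ is a smooth variety over a number field. Choose a projective compactification $\ol T$, and compactify the model of $(Y,D)$ over $T$ to a log pair $(\ol Y,\ol D)$ with a morphism to $\ol T$. Let $\ol G$ be the closure of $G$, and let $\ol H$ be very ample on $\ol Y$.

Choose a rational $\varepsilon>0$ such that $H-2N\varepsilon\ol H$ is ample on the generic fibre $Y$. Then
\begin{equation}\label{eq:rel}
N(K_{\ol Y}+\ol D)+H_T\sim_\QQ\ol G+2N\varepsilon\ol H+G',
\end{equation}
for some effective $\QQ$-divisor $G'$ and some divisor $H_T$ pulled back from $\ol T$. Let $\ol Z$ be the union of $\ol G$, $G'$ and the conjugates of the set given by Theorem \ref{thm:ineq} for $(\ol Y,\ol D)$, $\ol H$ and $\varepsilon$. Let $Z\subsetneq Y$ be its generic fibre.

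Now fix $L$ and $\Sigma$, and put $\Gamma=c(\Sigma)\setminus Z$. Choose a regular finitely generated ring $R\supset R_0$ with fraction field $L$. If $\Delta\neq0$, choose it so that $\Sigma$ consists of orbifold $R$-points of our model. Put $V=\Spec(R\otimes\QQ)$, and fix a smooth projective compactification $\ol V$ mapping to $\ol T$, with a projective embedding. We regard the elements of $\Gamma$ as rational maps $\ol V\dashrightarrow\ol Y$.

A regular local ring is dominated by a valuation ring with the same fraction field and the same residue field. It follows that the points of $\Sigma$ lift to $X'(L)$. It also follows that points of $X'(L)$ can be specialized at any closed point of $V$.

\emph{Step 1: for each closed point $v\in V$, the maps in $\Gamma$ take only finitely many values outside $\ol Z$ at $v$.} Let $F$ be the residue field of $v$, and choose $S$ so that $v$ extends to $R\to\OO_{F,S}$. Let $y\in\Gamma$ be defined at $v$, with $y(v)\notin\ol Z$. By specialization, $y(v)$ lifts to an $F$-point of the fibre of $X'$ whose image in $X$ is orbifold outside $S$. By $(\dagger)$, \eqref{eq:rel} and Theorem \ref{thm:ineq}(2), we have
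\begin{align*}
N\cdot N_S^{(1)}(\ol D,y(v))&\leq h_{\ol G}(y(v))+O(1)\\
&\leq Nh_{K_{\ol Y}+\ol D}(y(v))-2N\varepsilon h_{\ol H}(y(v))+O(1)\\
&\leq N\cdot N_S^{(1)}(\ol D,y(v))-N\varepsilon h_{\ol H}(y(v))+O(1).
\end{align*}
The constants do not depend on $y$, so Northcott's theorem applies. If $L$ is a number field, this finishes the proof.

\emph{Step 2: the maps in $\Gamma$ have bounded degree.} Given $y\in\Gamma$, restrict it to a general linear curve section $C\subset\ol V_{\ol\QQ}$. The genus of $C$, the number of points of $C\setminus V$ and the degree of $H_T$ on $C$ are bounded independently of $y$. Applying $(\dagger)$ at the points of $C\cap V$, we get
\[
N\cdot\#(y|_C)^{-1}(\ol D)\leq\deg(y|_C)^*\ol G+O(1).
\]
The computation of Step 1, now with Theorem \ref{thm:ineq}(1), bounds $\deg(y|_C)^*\ol H$.

Embed $\ol Y\subset\PP^e$ by $\ol H$. An effective divisor of bounded degree on $\ol V$ is contained in a hypersurface section of bounded degree, as one sees by a finite linear projection. So there is an integer $d$ such that every $y\in\Gamma$ is represented by a vector in $\mathcal W=H^0(\ol V_{\ol\QQ},\OO(d))^{e+1}$. Choose one vector for each $y$.

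\emph{Step 3: finiteness.} Suppose that $\Gamma$ is infinite. Then its closure in $\mathcal W$ has a positive-dimensional irreducible component $\mathcal H$, and $\Gamma\cap\mathcal H$ is dense in $\mathcal H$. Take distinct maps $y,y'\in\Gamma\cap\mathcal H$. Choose $v\in V(\ol\QQ)$ at which neither vector vanishes, with $y(v)\neq y'(v)$ and $y(v)\notin\ol Z$. Evaluation at $v$ is a non-constant rational map $\mathcal H\dashrightarrow\PP^e$ whose image is not contained in $\ol Z$. So it takes infinitely many values outside $\ol Z$ on $\Gamma\cap\mathcal H$, contradicting Step 1.
\end{proof}

Theorem \ref{thm:A} is trivial if $X$ is special. Otherwise it is the case $\Delta=0$, $c=c_X$ of Theorem \ref{thm:C}.

\section{Non-constant points and Bogomolov--Tschinkel's threefolds}\label{sec:bt}

To prove Theorem \ref{thm:B}, we combine boundedness with the classical rigidity argument of Kobayashi--Ochiai. As in \cite[\S3]{BJR}, the contact conditions pass from the members of a family to its evaluation map.

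\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $V$ is smooth, projective and of positive dimension. Replace $V$ by its geometric generic linear curve section, enlarging $k$. This preserves density and non-constancy, so we may assume that $V=C$ is a curve.

Take the data of Proposition \ref{prop:G}, and apply Theorem \ref{thm:ineq}(1) with $\varepsilon=1/(2N)$. Let $\Gamma$ be the set of non-constant maps $y\colon C\to Y$ that lift to $X'$ and whose image is not contained in $Z\cup G$. By $(\dagger)$,
\[
N\cdot\#y^{-1}(D)\leq\deg y^*G=N\deg y^*(K_Y+D)-\deg y^*H .
\]
Hence $\deg y^*H\leq2NA(g+1)$, and the closure of $\Gamma$ in the Hom-scheme is of finite type.

If the theorem fails, this closure has a component $\mathcal H$ for which $C\times\mathcal H\to C\times Y$ is dominant. Let $\ev\colon C\times\mathcal H\to Y$ be the evaluation map. Shrink $\mathcal H$ so that it is smooth and $\ev^{-1}(D\cup G)_{\mathrm{red}}$ is \'etale over it. Restricting to one member of $\Gamma\cap\mathcal H$, we see from $(\dagger)$ that every component of $\ev^{-1}(D)$ has multiplicity at least $N$ in $\ev^*G$.

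Multiply a basis $(u_i)$ of $H^0(Y,\OO(H))$ by the equation of $G$, to get sections $s_i$ of $\OO(N(K_Y+D))$. Logarithmic forms pull back to forms with at most simple poles. So $\ev^*s_i$ is a regular section of $S^N\Omega^q_{C\times\mathcal H}$, where $q=\dim Y$. Since $C$ is proper, its component in the pullback of $S^N\Omega^q_{\mathcal H}$ comes from a tensor $t_i$ on $\mathcal H$. This tensor is nonzero, because evaluation at a general point of $C$ is dominant. Therefore $\ev^*(u_i/u_0)=t_i/t_0$ is constant along $C$. As $H$ is very ample, the maps in $\mathcal H$ are constant, a contradiction.
\end{proof}

\begin{lemma}\label{lem:bt}
For every BT-threefold, the fibration $X\to B$ is of general type.
\end{lemma}

\begin{proof}
An equation of $D$ vanishes to order at least $m$ along each component of its preimage, and logarithmic forms pull back with at most simple poles. So, for $m\mid N$, the sections of $N(K_B+(1-\frac1m)D)$ pull back to sections of $S^N\Omega^2_X$.

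Let $F$ be a fibre of the elliptic fibration of $B$. Numerically, $K_B$ is a positive multiple of $F$ plus an effective divisor. The divisors $F$ and $D$ are nef, and $F\cdot D>0$ because $D$ has genus at least two. So $K_B+(1-\frac1m)D$ is big.
\end{proof}

Corollary \ref{cor:bt} follows from Lemma \ref{lem:bt} and Theorem \ref{thm:C}.

\subsection{Geometrically special varieties}
Following \cite{JR}, a projective variety $X$ over an algebraically closed field is \emph{geometrically special} if every dense open contains a point $u$ with this property: for some pointed smooth projective curve $(C,c_0)$, the graphs of the maps $(C,c_0)\to(X,u)$ are dense in $C\times X$.

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Let $X$ be a BT-threefold and $V$ a variety over a finitely generated field $K$. By Lemma \ref{lem:bt} and Theorem \ref{thm:B}, the maps $V\dashrightarrow X$ with non-constant projection to $B$ are not dense in $X_{K(V)}$. Any other non-constant map lands in a singular fibre or dominates a smooth fibre $X_b$ with $b\in B(K)$. As $X\to B$ is not isotrivial, Faltings's isogeny theorem implies that such points $b$ are not dense in $B$ \cite[Lemma~8.7]{BJR}. This proves the first assertion.

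Now let $X$ be non-special, and let $u$ be a point at which the core map is defined. The maps $(C,c_0)\to(X,u)$ contracted by $c_X$ lie in the closure of one fibre. By Theorem \ref{thm:B}, the graphs of the others are not dense in $C\times X$. So $X$ is not geometrically special.
\end{proof}

\end{document}
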